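\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sec}{Sec}
\numberwithin{equation}{section}

\title[Special Cremona transformations in higher dimension]{Special Cremona transformations with base locus of dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

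\begin{document}

\begin{abstract}
Special Cremona transformations with base locus of dimension at most three were classified by Crauder, Katz, Ein, Shepherd-Barron and Staglian\`o. We treat all higher dimensions, without assuming Hartshorne's conjecture. The quadratic ones come from the Severi varieties of dimension $4$, $8$ and $16$; this completes the classification of special quadratic Cremona transformations. The others are Pfaffian quartic transformations of $\PP^8$, or possibly transformations of type $(3,7)$ of $\PP^9$, whose existence we leave undecided. Thus the special Cremona transformations of $\PP^n$ are classified for every $n\neq9$.
\end{abstract}

\maketitle

\section*{Introduction}
A birational map $\varphi:\PP^n\dashrightarrow\PP^n$ over $\mathbb C$ is a \emph{special Cremona transformation} if its base scheme $X$ is smooth and irreducible. It has \emph{type} $(a,b)$ if $\varphi$ is given by forms of degree $a$ and $\varphi^{-1}$ by forms of degree $b$. We put $r=\dim X$. The systematic study of these maps began with \cite{CK89,ESB}, and two classification results are basic.

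\begin{theorem}[\cite{ESB}, with \cite{Zak}]\label{severi}
The special Cremona transformations of type $(2,2)$ are those defined by the quadrics through one of the four Severi varieties: the Veronese surface in $\PP^5$, $\PP^2\times\PP^2\subset\PP^8$, $\GG(1,5)\subset\PP^{14}$, and the Cayley plane in $\PP^{26}$.
\end{theorem}

\begin{theorem}[\cite{CK89,CK91,ESB,St13,St}]\label{low}
The special Cremona transformations with $r\le3$ are of the twelve kinds \textup{I--XII} in Table~\ref{tab}.
\end{theorem}

For $r\geq4$, infinitely many numerical possibilities remained. Crauder and Katz \cite{CK91} bounded $a$ assuming Hartshorne's conjecture on complete intersections. Sarkar \cite{Sa} settled the case where $\varphi$ and $\varphi^{-1}$ have smooth base loci of different dimensions. Staglian\`o \cite{St} reduced the case $n=7$ to one candidate. For $a=2$, Russo \cite{Ru} obtained strong restrictions when $X$ is secant defective. He pointed out that the types $(2,r+2)$ in $\PP^{2r+2}$ might occur for $r\ge4$; Cremona transformations of these types, not necessarily special, exist for every $r$ \cite[Section~5]{HKS}. Our main result completes the quadratic case.

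\begin{theorem}\label{main}
Let $\varphi$ be a special quadratic Cremona transformation with $r\ge4$. Then $\varphi$ is of type $(2,2)$, and $X$ is $\PP^2\times\PP^2$, $\GG(1,5)$ or the Cayley plane.
\end{theorem}

In higher degree we prove the following.

\begin{theorem}\label{higher}
Let $\varphi$ be a special Cremona transformation with $a\ge3$ and $r\ge4$. Then $r=5$, and either
\begin{enumerate}[(A)]
\item $n=8$, the type is $(4,7)$, and $X$ is defined by the $8\times8$ Pfaffians of a $9\times9$ skew-symmetric matrix of linear forms; or
\item $n=9$, the type is $(3,7)$, and $X$ has Picard number at least two.
\end{enumerate}
\end{theorem}

Case (A) occurs. We have neither an example of case (B) nor a proof that there is none, and this is the only entry of Table~\ref{tab} in doubt. For $n\neq9$, it follows that $\PP^n$ has a special Cremona transformation if and only if $n\in\{3,4,5,6,8,14,26\}$.

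\begin{table}[htbp]
\centering
\begin{tabular}{|c|c|c|c|l|}
\hline
 & $r$ & $n$ & Type & Base locus\\ \hline
I &1&3&$(3,3)$& determinantal curve\\
II &1&4&$(2,3)$& elliptic quintic\\ \hline
III &2&4&$(3,2)$& elliptic scroll of degree $5$\\
IV &2&4&$(4,4)$& determinantal surface\\
V &2&5&$(2,2)$& Veronese surface\\
VI, VII &2&6&$(2,4)$& surfaces of degrees $7$ and $8$\\ \hline
VIII &3&5&$(5,5)$& determinantal threefold\\
IX, X &3&8&$(2,5)$& threefolds of degrees $12$ and $13$\\
XI, XII &3&6&$(3,5)$& threefolds of degrees $14$ and $13$\\ \hline
XIII &4&8&$(2,2)$& $\PP^2\times\PP^2$\\
XIV &5&8&$(4,7)$& Pfaffian fivefold\\
XV &8&14&$(2,2)$& $\GG(1,5)$\\
XVI &16&26&$(2,2)$& Cayley plane\\ \hline
? &5&9&$(3,7)$& existence undecided\\ \hline
\end{tabular}
\caption{Special Cremona transformations.}\label{tab}
\end{table}

Section~\ref{prelim} contains background material and a comparison of the two contractions of the graph of $\varphi$ by means of second Chern classes. The comparison determines the type when $K_X$ is a multiple of the hyperplane class.

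Section~\ref{quad} proves Theorem~\ref{main}. The main case is $n=2r+2$, where Barth's theorem gives no information. As in the work of Ionescu and Russo \cite{Ru,IR10,IR13}, we use the tangential projection and the lines through a general point. Here the image of the tangential projection is a determinantal hypersurface, and this forces $X$ to contain many lines. They yield an adjunction fibration of $X$ over a base of dimension at most three, and we exclude each dimension in turn. Section~\ref{high} proves Theorem~\ref{higher}, and Section~\ref{ex} recalls the examples.

Some steps consist of expanding power series and solving small linear systems. We record the intermediate equations so that they can be checked.

\section{Preliminaries}\label{prelim}

\subsection{The graph of a special Cremona transformation}
We assume $r\geq4$ throughout. Let $Y$ be the base locus of $\varphi^{-1}$, and put $m=n-r-1$ and $m'=n-\dim Y-1$. The graph $W\subset\PP^n\times\PP^n$ is the blow-up of $X$. Let $\pi,\pi'$ be its projections, $H,H'$ the two hyperplane classes, and $E$ the exceptional divisor of $\pi$.

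\begin{fact}[\cite{ESB}]\label{graph}
We have $m\ge2$ and $a,b\geq 2$. The exceptional locus of $\pi'$ is a prime divisor $E'$, and $\pi(E')$ is swept out by the $a$-secant lines of $X$. Near a general point of $Y$ the map $\pi'$ is the blow-up of $Y$, and its fibre is a linear $\PP^{m'}$ meeting $X$ in a hypersurface of degree $a$. Moreover
\[
H'=aH-E,\quad H=bH'-E',\quad -K_W=mH'+m'H,\quad n+1=am+m'=m+bm'.
\]
\end{fact}

By Kawamata--Viehweg vanishing, $qH'+jH$ has no higher cohomology for $q\ge0$ and $j\ge-1$. Hence
\begin{equation}\label{chi}
\chi(\I_X^q(aq))=\tbinom{n+q}{n},\qquad \chi(\I_X^q(aq-1))=h^0(\I_X^q(aq-1))=0\qquad(1\le q<b).
\end{equation}
Let $N$ be the normal bundle of $X$. The bundle $Q=N^*(a)$ is globally generated, and we normalize its Segre classes by $s_1(Q)=c_1(Q)$. Put
\begin{equation}\label{de}
d_j=H^jH'^{\,n-j},\qquad e_j=s_j(Q)H^{r-j}=a\,d_{r+1-j}-d_{r-j}.
\end{equation}
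The sequence $d_j$ is log-concave, with $d_0=1$, $d_1=b$ and $d_{r+1}=a^m$. The blow-up formula \cite[15.4]{Ful} gives
\begin{equation}\label{ch2}
2\ch_2(T_W)=(n+1)H^2-2c_1(N)E+(m+2)E^2,
\end{equation}
where $DE$ denotes the class of $\pi^{-1}(D)$ for a divisor $D$ on $X$.

\subsection{Comparing second Chern classes}
Suppose first that $m'=1$. Then $d_2=b^2-\deg Y$. No hypersurface of degree $t<b$ contains $Y$, because $tH'-E'$ is negative on a general line of the source. So $d_2\le b^2-b$.

Let $J\subsetneq E'$ be the union of the fibres of $\pi'$ of dimension at least two. Its image has codimension at least four. Over the complement $U$ of this image, $\pi'$ is a smooth blow-up \cite[Proposition~1.4]{AR}. Define
\[
\N=N^*_{W/\PP^n\times\PP^n}(H),\qquad \Gamma=d_2H'^2-c_2(\N).
\]

\begin{lemma}\label{gamma}
Put $\tau=c_1(N)-\frac12(m+a(m+2))H$, $\beta=\frac{b+1}2-a$ and $\delta=d_2-\binom b2-1$.
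\begin{enumerate}[(i)]
\item $\Gamma=\tau E-\beta HH'+\delta H'^2$.
\item $\Gamma$ is represented by a cycle supported on $J$. In particular
\begin{equation}\label{t01}
\tau\, s_{r-1}(Q)=\beta b-\delta,\qquad \tau\, s_{r-2}(Q)H=\beta d_2-\delta b.
\end{equation}
\item $\Gamma\cdot S\ge0$ for every smooth projective surface $S\subset W$ with $S\cap J$ finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The conormal sequence gives $c_1(\N)=-bH'$ and
\begin{equation}\label{chN}
2\ch_2(\N)=H^2-2bHH'+(n+1)H'^2-2\ch_2(T_W).
\end{equation}
Now (i) follows from \eqref{ch2} and Fact~\ref{graph}.

Let $\F$ be the kernel of the map $\O^{n+1}\to\O(b)$ defining $\varphi^{-1}$. It is locally free on $U$, with second Chern class of degree $d_2$. Over $U$, the graph is the zero scheme of a regular section of $\O(1)\boxtimes\F^*$. So $\N\simeq\pi'^*\F$ off $J$, and $\Gamma$ vanishes there. Intersecting with $H'^{\,n-2}$ and $HH'^{\,n-3}$ gives \eqref{t01}.

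For (iii), translate the map $\pi'|_S$ along a general curve germ $(\Delta,0)$ through the identity of $\mathrm{PGL}_{n+1}$. All but finitely many points of $S\times\Delta$ map to $U$. Extend the pull-back of $\F$ to a reflexive sheaf $\G$ on $S\times \Delta$. It is flat over $\Delta$, and $\G_0$ is torsion free with double dual $\N|_S$. Hence $d_2H'^2\cdot S=c_2(\G_0)\ge c_2(\N|_S)$.
\end{proof}

We now allow any $m'$.

\begin{proposition}\label{scalar}
Suppose that $K_X$ is numerically an integer multiple of $H$. Then either $(a,b)=(2,2)$, or $m'=1$, $m=2$ and $K_X\equiv0$.
\end{proposition}

\begin{proof}
Write $c_1(N)\equiv\nu H$. Let $m'\ge2$. On a plane in a general fibre of $E'\to Y$, the class $2\ch_2(T_W)$ has degree $m'+2$. By \eqref{ch2} this reads $a(m-2\nu+(m+2)a)=2$. So $a=2$ and $2\nu=3m+3$. A general plane of the target misses $Y$, and on it \eqref{ch2} reads
\[
n+1=(n+1)b^2-2\nu b(2b-1)+(m+2)(2b-1)^2 .
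\]
Since $(n+1)(b-1)=(2b-1)m$, this reduces to $b=2$.

Let $m'=1$, so that $b=(a-1)m+1$. We have $\tau\equiv tH$ with $2t\in\mathbb Z$, and \eqref{t01} gives
\[
t(ad_2-b)=\beta b-\delta=b^2-ab+1-d_2,\qquad ta(d_2^2-bd_3)=\delta(b^2-d_2).
\]
The first equation implies $t>-\frac12$, because $2b^2-(2a+1)b+2+(a-2)d_2>0$. If $t>0$, the second equation and log-concavity give $\delta\ge0$. Then $2(\beta b-\delta)\le b(b-3)<ad_2-b$, so $t<\frac12$. Therefore $t=0$. Now $\delta=\beta=0$, which means $m=2$ and $\nu=n+1$.
\end{proof}

\subsection{Lines, fibrations and adjunction}
By a \emph{fibration} of $X$ we mean either a surjective morphism with connected fibres onto a normal variety, or the almost holomorphic quotient by chains of lines from some covering families \cite[IV.3--IV.4]{Ko}. A general fibre is smooth with trivial normal bundle, and the limits of general fibres cover $X$. In the second case, every curve in such a limit is numerically a linear combination of the given lines. In both cases, the transform of a very ample divisor of the base is numerically trivial on these limits. It is positive on the non-contracted curves through a general point.

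A variety $F$ is \emph{secant defective} if $\dim\Sec F\le2\dim F$.

\begin{fact}[\cite{BS}, Chapters 6, 7 and 14; \cite{BSW}]\label{adj}
Let $H$ be very ample on a manifold $X$ of dimension $r$.
\begin{enumerate}[(i)]
\item The non-trivial fibres of a birational extremal contraction have dimension at least the length of the ray.
\item Let $r=4$, and suppose $X$ is not covered by lines $l$ with $-K_X\cdot l\ge3$. Then $(X,H)$ has a reduction $(X_1,H_1)$, and $K_{X_1}+2H_1$ is nef unless $(X_1,H_1)=(\PP^4,\O(2))$.
\item Let $X\to Z$ be a morphism with connected fibres onto a normal variety of dimension $s<r$, such that $K_X+(r-s+1)H$ is the pull-back of an ample line bundle. If $s\le3$ and $r\ge2s-1$, then $Z$ is smooth and $X$ is a projective bundle over $Z$.
\end{enumerate}
\end{fact}

\begin{fact}\label{fano}
Let $F\subset\PP^N$ be a manifold of dimension $f$, covered by lines, with $-K_F=iH$.
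\begin{enumerate}[(i)]
\item \textup{\cite{Fuj}} If $i=f-1\geq2$, then $F$ is a cubic, an intersection of two quadrics, a linear section of $\GG(1,4)$, $\PP^2\times\PP^2$, or a threefold of degree $6$ or $7$. The threefolds of degree $3,4,5,6,7$ have respectively $6$, $4$, $3$, at most $3$, and $1$ lines through a general point.
\item \textup{\cite{Mu,Wi}} If $i=f-2\ge3$, then either $\deg F\le14$ and $F$ is secant defective, or $F$ is one of the following: $LG(3,6)$, $\PP^3\times\PP^3$, a hyperplane section of one of these, the adjoint variety of $G_2$, the product of $\PP^2$ and a quadric threefold, or $\PP_{\PP^3}(\O(1)^2\oplus\O(2))$.
\item \textup{\cite{HK}, \cite[Proposition~2.5]{IR10}, \cite{Wi}} If $f\ge7$ and $3i>2f$, then $F$ is conic-connected, hence secant defective.
\end{enumerate}
\end{fact}

\begin{fact}\label{small}
Let $V\subset\PP^N$ be a nondegenerate connected manifold of dimension $v$, scheme-theoretically cut out by quadrics.
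\begin{enumerate}[(i)]
\item \textup{\cite{IR13}} If $v>2(N-v)$, then $V$ is a complete intersection.
\item \textup{\cite{Zak}} If $\Sec V\ne\PP^N$ and $2N=3v+4$, then $V$ is a Severi variety.
\item \textup{\cite{Fuj82}, with linear normality from \cite{BEL}} If $\Sec V\ne\PP^N$ and $(v,N)=(3,7)$, then $V$ is a hyperplane section of $\PP^2\times\PP^2$.
\end{enumerate}
\end{fact}

\subsection{Projective degrees of systems of quadrics}
Let $\LL\subset\PP^k$ be a local complete intersection that is the base scheme of a system of quadrics. The projective degrees $p_0=1,p_1,\dots,p_k$ of the system depend only on $\LL$ \cite[4.4]{Ful}. They are log-concave, and they do not increase when $\LL$ is enlarged. The numbers $2^j-p_j$ are additive over disjoint unions. We put $\sigma(\LL)=2^k-p_k$.

If $\LL$ lies in a hyperplane, with degrees $q_j$ there, then
\begin{equation}\label{cone}
p_j=1+q_0+\dots+q_{j-1}.
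\end{equation}
Indeed, on the blow-up of $\LL$ the class of the quadrics is the sum of a general hyperplane and the strict transform of the given one. Put $B_s(j)=\sum_{u<s}\binom ju$. For a complete intersection of $c$ quadrics in a linear subspace of codimension $s$, formula \eqref{cone} gives
\begin{equation}\label{ci}
p_j=2^cB_s(j-c)\qquad(j\ge c).
\end{equation}
This increases with $c$. It is a lower bound for any $\LL$ of codimension at least $c$ in such a subspace.

\section{Proof of Theorem \ref{main}}\label{quad}
Let $a=2$, so that $n=2r+3-m'$ and $r=bm'-2$. The variety $X$ is nondegenerate and linearly normal, and $\Sec X$ is a hypersurface.

If $m'\ge2$, then $X$ is conic-connected \cite[Section~4]{Ru}. By \cite[Theorem~2.2]{IR10}, a linearly normal conic-connected manifold with $r\ge4$ and $n\le2r+1$ either has Picard group $\mathbb ZH$, or is a rational normal scroll, $\PP^2\times\PP^3$ or $\PP^2\times\PP^2$. The scrolls in question have $\Sec X=\PP^n$. For $\PP^2\times\PP^3$ we would have $m'=2$ and $r$ odd. So Proposition~\ref{scalar} and Theorem~\ref{severi} give the result.

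From now on $m'=1$, and we seek a contradiction. We have
\[
k:=r-1\ge3,\qquad n=2r+2,\qquad b=k+3,\qquad \beta=k/2,\qquad \tau=K_X+\tfrac k2H .
\]
By Proposition~\ref{scalar}, $K_X$ is not numerically an integer multiple of $H$. Both $Y$ and the family of secant lines of $X$ are irreducible of dimension $2r$. So a general secant line is a general fibre of $E'\to Y$.

\subsection{Numerical invariants of the tangential projection}
Fix a general point $x\in X$. The lines of $X$ through $x$ form a smooth scheme $\LL\subset\PP^k$, of dimension $-K_X\cdot l-2$ at a line $l$ \cite[Section~2]{Ru}. Since $X$ is cut out by quadrics, $\LL$ is the base scheme of the second fundamental form, and $X\cap T_xX$ is the cone over $\LL$. Let $p_j$ be the projective degrees of $\LL$, and put $p=p_k$.

Let $\widetilde X$ be obtained by blowing up $x$ and then the strict transform of this cone, with exceptional divisors $A$ and $C$. The classes $H-A$ and $T=H-2A-C$ are base point free. The second defines the tangential projection $\widetilde X\to E_x=\pi^{-1}(x)\simeq\PP^{k+2}$. It sends $y$ to the point over $x$ of the secant line $\langle x,y\rangle$, so it is birational onto a hypersurface $\Sigma\not\subset J$.

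We claim that $E'\cap E_x=\Sigma$. Every point of $E'$ lies on a line contracted by $\pi'$. If such a line meets $E_x$ and is not in $E$, it is a secant or tangent line through $x$, and it meets $E_x$ on $\Sigma$. The contracted lines in $E$ meeting $E_x$ correspond to trivial quotients of $Q|_l$ with $l\in\LL$. If $-K_X\cdot l=j$, then $Q|_l=\O(1)^{j+1}\oplus\O^{r+1-j}$, so these lines meet $E_x$ in a set of dimension at most $r-2$. This proves the claim set-theoretically. Since a general secant line is transversal to $E$, it holds for divisors. Hence $T^r=\deg\Sigma=b$.

Let $\Pi\subset E_x$ be a general plane, and let $\Omega\subset\widetilde X$ be its preimage, a smooth irreducible curve.

\begin{lemma}\label{local}
The following hold:
\begin{enumerate}[(i)]
\item $\deg X=r+3+p_0+\dots+p_k$;
\item $\delta\ge k$, and so $\binom b2+r\le d_2\le b^2-b$;
\item for every $j$,
\begin{equation}\label{omega}
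(K_X+jH)\cdot\Omega\le(2j-k+2)p+j(k+3)-(k+1)(k+2);
\end{equation}
\item $p\le M_k:=\binom{k+2}2-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The conormal bundle of the strict transform of the cone, twisted by $H-2A$, is globally generated and has degree zero on the rulings. So $C$ is covered by curves on which both $T$ and $H-A$ vanish. Therefore $C\cap\Omega=\emptyset$, and
\[
\deg X-1-b=(H-A)^r-T^r=(A+C)\sum_j(H-A)^{k-j}T^j=\sum_jp_j .
\]

(ii) Let $S\subset W$ be the strict transform of the plane through three general points of $X$. It is a sextic del Pezzo surface. Three of its six lines are general secant lines, and the other three are general lines in general fibres of $E\to X$. They miss $J$ and their sum is ample, so $S\cap J$ is finite. Lemma~\ref{gamma} gives $0\le\Gamma\cdot S=\delta-2\beta$.

(iii) Let $\G$ be the restriction to $\Pi$ of the sheaf of relative differentials of $\pi'$. The map $\pi'$ embeds $E_x$ linearly. Comparing the conormal bundles of $E_x$ in $\PP^n$ and in $W$, we obtain
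\[
0\to\O_\Pi(-1)^{k+2}\to\O_\Pi(1)\oplus\O_\Pi^{k+1}\to\G\to0 .
\]
The determinant defines the integral curve $\Psi=E'\cap\Pi$, whose normalization is $\Omega$. So $\G$ is torsion free of rank one on $\Psi$, and $\chi(\G)=k+4$.

Each point of $\Omega$ gives a contracted line through $x$, and $\G$ surjects onto its cotangent space at the point over $x$. These cotangent spaces form the line bundle $\O_\Omega(H-A)$, of degree $b+p$. Thus $\G$ embeds in the direct image of this line bundle and generates it. Comparing Euler characteristics gives $g(\Omega)\le p$. Now \eqref{omega} follows from $2g(\Omega)-2=K_X\cdot\Omega+kp+kb$ and $H\cdot\Omega=b+2p$.

(iv) For $v\in\Psi$, choose a minimal generator $\vartheta_v$ of $\G_v$ that generates $\O_\Omega(H-A)$ at all points over $v$. Let $\ell_v$ be the length of $\G_v/\O_\Psi\vartheta_v$. Then
\[
\sum_v\ell_v=\chi(\G)-\chi(\O_\Psi)-(b+p)=\tbinom{k+2}2-p .
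\]
If some $\G_v$ needs $j\ge3$ generators, the quotient has a presentation with $j-1$ generators and $j$ relations vanishing at $v$. Then $\ell_v\ge3(j-1)-j\ge3$, and we are done. Assume that every $\G_v$ needs at most two generators.

Write $\Gamma=\sum\mu_j\Gamma_j$, where the $\Gamma_j$ are the codimension two components of $J$. Suppose $\Gamma_j$ meets $\Pi$. Then $\Gamma_j\not\subset E$, because $\Sigma\not\subset J$. By our assumption $\pi'(\Gamma_j)$ has codimension exactly four. Restrict $\pi'$ over a general $\PP^4$, and let $S$ be a resulting fibre over $\pi'(\Gamma_j)$. By the main theorem of \cite{AW}, $S$ is a plane, or a possibly reducible quadric whose normal bundle in the fourfold is the spinor bundle.

No component of $S$ in $\Gamma_j$ is a plane: the lines in these planes would form a $2r$-dimensional family of secant lines inside $J$. So $S$ is an irreducible quadric. The spinor bundle has $c_2=1$ and $\ch_2=0$. Hence $\Gamma_j\cdot S=1$, and \eqref{chN} gives $\Gamma\cdot S=1$. Thus $\mu_j=1$.

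The relative differentials have rank at least two along each $\Gamma_j$. So $\ell_v$ is at least the length of $\Pi\cap\bigcup\Gamma_j$ at $v$. Therefore $\sum\ell_v\ge\Gamma\cdot\Pi=\delta\ge3$.
\end{proof}

\subsection{Reducing to three kinds of fibration}
Since $M_k<2^k$, the scheme $\LL$ is not empty. Let $i$ be the maximum of $-K_X\cdot l$ for $l\in\LL$, and put
\[
L=K_X+iH\not\equiv0 .
\]
Write $\LL=\LL^v\sqcup\LL^h$, where $\LL^v$ consists of the lines with $L\cdot l=0$.

\begin{lemma}\label{product}
Let $F,F'$ be the fibres through $x$ of two fibrations. Suppose that they have positive complementary dimensions, that they are transversal at $x$, and that $F'$ is rationally connected. Then $F$ is not a linear space.
\end{lemma}

\begin{proof}
Suppose $F=\PP^e$. Let $D$ be the transform of a very ample divisor under the second fibration. It is trivial on the limits of $F'$ and positive on the lines of $F$. If infinitely many limits of $F$ passed through a point, they would sweep out a cone of dimension greater than $e$, whose curves are numerically multiples of a line. This cone would meet $F'$ in a curve, which is impossible. By Zariski's main theorem, the limits of $F$ are the fibres of a $\PP^e$-bundle $X\to Z$.

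A subvariety on which $D$ is numerically trivial is finite over $Z$. So only finitely many limits of $F'$ pass through any point, and the second fibration is also given by a morphism $X\to Z'$. Take $D$ to be pulled back from $Z'$. The relation $D^{e+1}=0$ on the projective bundle shows that $K_{X/Z}$ is numerically proportional to $D$. Hence $F'\to Z$ is \'etale. It is an isomorphism, as $Z$ is rationally connected. Thus $X\simeq Z\times\PP^e$.

Now $2r+3=(e+1)u$, where $u=h^0(F',H)$. The Segre embedding gives $\binom{e+1}2\binom u2$ independent quadrics through $X$. There are only $2r+3$, so $e(u-1)\le4$. Both $e+1$ and $u$ are odd and greater than one, so $r=3$, a contradiction.
\end{proof}

Call a fibration \emph{adapted} if it contracts the lines of $\LL^v$ and $L$ is numerically trivial on its fibre $F$ through $x$. The quotient by the lines of $\LL^v$ is adapted. For an adapted fibration put
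\[
f=\dim F,\qquad s=r-f\ge1,\qquad c=f+1-i .
\]
Then $-K_F=iH$, and $\LL^v$ has codimension $c$ in the space $\PP^{f-1}\subset\PP^k$ of directions tangent to $F$.

\begin{lemma}\label{hor}
The scheme $\LL^h$ is a proper subscheme of some $\PP^{s-1}$ disjoint from $\PP^{f-1}$. If $c=0$, it lies in a $\PP^{s-2}$. In particular $\LL^v$ and $\LL^h$ are cut out by quadrics, and
\begin{equation}\label{lower}
p\ge2^cB_s(k-c)-\sigma(\LL^h),
\end{equation}
where $\sigma(\LL^h)\le2B_{s-1}(k-1)$ always, and $\sigma(\LL^h)\le B_{s-1}(k)$ if $c=0$.
\end{lemma}

\begin{proof}
Let $F'$ be the fibre through $x$ of the quotient by the lines of $\LL^h$. Choose a minimal set of these families that gives the same quotient, with classes $l_j$. If $F$ and $F'$ have a common tangent direction at $x$, then $F\cap F'$ contains a curve $\gamma\equiv\sum\alpha_jl_j$ through $x$. Since $L\cdot\gamma=0$ and $L\cdot l_j>0$, some $\alpha_j$ is negative. Let $D$ come from the quotient by the families with $\alpha_j>0$. From $D\cdot\gamma\ge0$ we see that this quotient also contracts the families with $\alpha_j<0$. This contradicts minimality. So the tangent spaces are independent, and the statement follows from Lemma~\ref{product} and \eqref{ci}.
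\end{proof}

For the general fibre $F$ of any fibration, put $y_j=s_j(Q)H^{f-j}\cdot F$ for $0\le j\le f$. These numbers are positive, because $H'$ is big on $\pi^{-1}(F)$. Write $z=1-2t$. Since the normal bundle of $F$ in $X$ is trivial, any embedding $F\subset\PP^N$ by $H$ gives
\begin{equation}\label{yseries}
\sum y_jt^j\equiv\frac{z^s}{(1-t)^{n-N}}\sum_j s_j\bigl(N^*_{F/\PP^N}(2)\bigr)H^{f-j}\,t^j\pmod{t^{f+1}}.
\end{equation}
For a complete intersection of $c$ quadrics the right side is $2^cz^s/(1-t)^{r+2+s-c}$. With $\xi=\nu-j-1$, the coefficient of $t^j$ in $z^s/(1-t)^\nu$ has the sign of
\begin{equation}\label{sign}
\xi^2-(\nu+j-1)\quad(s=2),\qquad \xi\bigl(\xi^2-3(\nu+j-1)+2\bigr)\quad(s=3).
\end{equation}
Take $j=f$, or $j=\nu-1$ when $s=2$ and $c\ge5$. We obtain the following.

\begin{lemma}\label{pos}
Suppose that $F$ is a complete intersection of $c$ quadrics and is covered by lines. If $s=2$, then $c\le1$. If $(s,c)$ is $(2,1)$ or $(3,0)$, then $r\le7$. If $(s,c)=(3,1)$, then $r\le6$. Finally $(s,c,r)\ne(3,2,6)$. \qed
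\end{lemma}

\begin{lemma}\label{list}
An adapted fibration has $s\le2$ or $(s,c)=(3,0)$.
\end{lemma}

\begin{proof}
Suppose not, and let first $f\ge4$. Lemma~\ref{pos} excludes $(s,c)=(3,1)$. If $s=3$ and $c\ge2$, then $k\ge6$ and \eqref{lower} gives $p\ge2k^2-8k+8$. If $s\ge4$, then $k\ge7$, and \eqref{lower} gives $p\ge\binom k{s-1}\geq\binom k3$ for $c=0$ and $p\ge2\binom{k-1}{s-1}\geq2\binom{k-1}3$ for $c\ge1$. All these bounds exceed $M_k$.

Let $f\le3$, so that $\sigma(\LL^v)\le B_3(k)$. If $i=2$, then $\LL^h$ is empty. If $i=3$, it is finite and lies in a $\PP^{k-3}$. If $i=4$, it has dimension at most one and lies in a $\PP^{k-4}$. For $k\ge6$ we get $\sigma(\LL^h)\le3\cdot2^{k-4}$, so $p\ge13\cdot2^{k-4}-B_3(k)>M_k$.

For $k\le5$, either $i=2$ and $p\ge2^k-2^{f-1}>M_k$, or $(i,k)=(3,5)$. In the last case $p\le18$ forces $f=3$ and $\LL^h$ to be four points spanning a plane. The fibre $F'$ of Lemma~\ref{hor} is then a del Pezzo threefold of degree four. This contradicts Lemma~\ref{pos}.
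\end{proof}

\begin{lemma}\label{nef}
The divisor $L$ is nef.
\end{lemma}

\begin{proof}
Otherwise $L$ is negative on an extremal ray. The non-trivial fibres of its contraction have dimension at least $i+1$. In the birational case this is Fact~\ref{adj}(i). In the other case the general fibre is not covered by lines, by the choice of $i$. So it is covered by minimal rational curves of anticanonical degree greater than $2i$, and has dimension at least $2i$.

These fibres meet the limits of fibres of the quotient by $\LL^v$ in finite sets. So this quotient has $s\ge i+1$, and Lemma~\ref{list} gives $i=2$ and $r=4$. Apply Fact~\ref{adj}(ii). The reduction is not $(\PP^4,\O(2))$, since that would give $h^0(H)\ge14$. So $L$ is a nef divisor plus the sum of the exceptional divisors, of which there is at least one. These have degree zero on the lines of $\LL^v$, so each contains a limit of such lines. But $L$ has degree $-1$ on the lines of an exceptional divisor.
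\end{proof}

By the base point free theorem, $L$ is the pull-back of an ample line bundle, also denoted by $L$, under a morphism $X\to Z$. This is an adapted fibration. From now on $F,f,s,c$ refer to it.

\subsection{Numerical invariants of the fibration}
Write $\chi(\O_X(t))=\sum_{j=0}^rh_j\binom{t+r-j}r$, so that $h_0=\chi(\O_X)$. By \eqref{chi},
\[
h_1=2r+3-(r+1)h_0,\qquad h_2=\tbinom{r+1}2h_0 .
\]
The divisor $K_X+jH$ has no sections for $j<i$. By Kodaira vanishing, $h_j=0$ for $j>r+1-i$, and $h_{r+1-i}=h^0(L)$. Put $l_j=L^jH^{r-j}$. We obtain
\begin{align}
\deg X&=2r+3+\tbinom r2h_0+h_3&&\text{if } i\ge r-2,\label{deg}\\
l_1&=3\deg X-8r-12-k(k-1)h_0&&\text{if } i=r-2.\label{l1}
\end{align}
Put $u_j=L\,s_j(Q)H^{r-1-j}$. By \eqref{t01},
\begin{equation}\label{u}
u_{r-1}=\tfrac k2b-\delta+(i-\tfrac k2)(2d_2-b),\qquad u_{r-2}=\tfrac k2d_2-\delta b+(i-\tfrac k2)(2d_3-d_2).
\end{equation}
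For $i=r-2$, we will use these formulas and Lemma~\ref{local}(ii) in the form
\begin{equation}\label{values}
\begin{array}{llll}
r=4:&u_3=22,&&19\le d_2;\\
r=5:&u_4=29+d_2,&u_3=154-6d_2+2d_3,&26\le d_2\le42;\\
r=6:&u_5=37+2d_2,&u_4=232-7d_2+3d_3,&34\le d_2\le56;\\
r=7:&&u_5=333-8d_2+4d_3.&
\end{array}
\end{equation}

If $X=\PP(\E)$ is a projective bundle over $Z$, then in $K$-theory
\begin{equation}\label{Qscroll}
Q=(n+1)\O(H)-\E(H)-T_Z^*(2H).
\end{equation}
Let $\varepsilon_j$ and $\zeta_j$ be the Chern roots of $\E$ and $T^*_Z$, and let $\theta$ be a class of codimension $s-q$ on $Z$. Pushing forward to $Z$, we find that $\theta\,s_j(Q)H^{f+q-j}$ is the coefficient of $t^j$ in
\begin{equation}\label{push}
\frac{t^q}{(1-t)^{r+2+s}}\int_Z\theta\,\prod(z-\zeta_j)\prod\frac{1-\varepsilon_j/(1-t)}{1-\varepsilon_j/t}.
\end{equation}

\subsection{Fibrations over a curve}
Let $s=1$. Then $f=k$, $\LL^h=\emptyset$, and $L\equiv\lambda F$ for an integer $\lambda\ge1$. Let $\widetilde F\subset\widetilde X$ be the strict transform of $F$, and put $\mu=T^k\cdot\widetilde F\ge0$. Intersecting $\Omega$ with a general fibre and with the fibre through $x$ gives $\deg F=p+\mu$. So \eqref{omega} becomes
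\begin{equation}\label{lam}
\lambda(p+\mu)\le(k+4-2c)p+k+1-c(k+3).
\end{equation}
Since $p\le M_k$, this forces $k\ge2c-1$. For $c\ge1$ it also gives $\lambda\le k+3-2c$.

Let $\eta_0,\dots,\eta_c$ be the analogues of the $h_j$ for $F$. They are symmetric, with $\eta_0=1$ and sum $\deg F$. Serre duality applied to $L+tH\equiv\lambda F+tH$ gives
\begin{equation}\label{dual}
h_{c+1-j}=h_j+\lambda(\eta_j-\eta_{j-1}).
\end{equation}

\begin{lemma}
We have $c\ge3$.
\end{lemma}

\begin{proof}
If $c=0$, then $h_2=0$, so $X$ is a scroll over an elliptic curve. By \eqref{push}, $e_r/\deg X$ is the coefficient of $t^r$ in $z^2/(1-t)^{r+4}$. This is negative by \eqref{sign}, whereas $e_r=2b-1$.

If $c=1$, Lemma~\ref{local}(i) gives $\deg X=3r+2$. Then \eqref{deg} gives $h_0=2/r$, which is absurd.

Let $c=2$. Since $\LL$ is cut out by quadrics, $F$ is not a cubic. By \eqref{dual} we have $\binom{r+2}2h_0=2r+3+\lambda(\deg F-3)$. As $h_0=1-g(Z)\le1$, it follows that $h_0=1$ and $\lambda(\deg F-3)=\binom r2-2$. By Fact~\ref{fano}(i) and $\lambda\le k-1$, we must have $k=3$ and $(\deg F,\lambda)=(5,2)$ or $(7,1)$. Then $\deg X=18+\lambda$ by \eqref{dual}. But $\LL$ has respectively $3$ points or $1$ point, and Lemma~\ref{local}(i) gives $\deg X=19$ or $21$.
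\end{proof}

\begin{lemma}\label{defective}
We have $h_0=1$. If $F$ is secant defective, then $c=3$ and $\deg F\ge18$.
\end{lemma}

\begin{proof}
We first show that some line of $X$ dominates $Z$. Suppose not, and take two general fibres $F_1,F_2$. The polar forms of the quadrics define a morphism $F_1\times F_2\to Y$, sending a pair to the image of its secant line. It is birational onto a variety of degree $\binom{2k}k(\deg F)^2$. This variety is a component of $\pi'(\pi^{-1}F_1)\cap\pi'(\pi^{-1}F_2)$, because near its general point each non-trivial fibre of $\pi'$ meets $E$ in exactly two points. By B\'ezout's theorem and $\deg F\ge p\ge2^c\geq8$, we get $y_k^2\ge64\binom{2k}k$. On the other hand, \eqref{u} gives
\[
\lambda y_k=u_{r-1}<\tfrac12k(k+3)+(k-4)(k+3)^2 .
\]
These inequalities are incompatible for $k\ge5$.

So some line $l$ dominates $Z$, and $h_0=1$. Only finitely many such lines pass through any point, since a cone of them would meet $F$ in a curve. They do not cover $X$, so they depend on at most $r-2$ parameters. Therefore $-K_X\cdot l\le1$, that is, $\lambda(F\cdot l)\ge i-1$.

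Suppose $F$ is secant defective. If $F\cdot l\ge2$, a point of $l\setminus F$ lies on infinitely many secant lines of $F$. These lie in $X$ and dominate $Z$, which is impossible. So $F\cdot l=1$ and $\lambda\ge k-c$. Then \eqref{lam} gives $c=3$ and $p\ge2k+8$.
\end{proof}

\begin{proposition}\label{s1}
The case $s=1$ does not occur.
\end{proposition}

\begin{proof}
Let $q_j$ be the projective degrees of $\LL\subset\PP^{k-1}$. We have $q_j=2^j$ for $j<c$, $q_c=2^c-\deg\LL$, and $p=2^c+q_c+\dots+q_{k-1}$. Summing the $h_j$ by \eqref{dual} and using Lemma~\ref{local}(i), we get
\begin{equation}\label{sum}
\sum p_j-r-3=\begin{cases}\binom{r+1}2+\lambda\eta_1&\text{if }c=3,\\ r(r+1)+\lambda\eta_2&\text{if }c=4.\end{cases}
\end{equation}

Let $c=3$. By Lemma~\ref{defective}, $F$ is one of the varieties listed in Fact~\ref{fano}(ii). For $LG(3,6)$ and $\PP^3\times\PP^3$, the scheme $\LL$ is a Veronese surface or two planes. Then \eqref{sum} reads $7\lambda=18$ or $9\lambda=31$, which is absurd. In the other cases $k=5$. Here $\lambda\le2$ divides $u_5=45$, so $\lambda=1$. Then \eqref{sum} gives $\eta_1=1+2q_3+q_4\ge17-2\deg\LL$. But the pairs $(\eta_1,\deg\LL)$ are $(7,4)$, $(9,2)$, $(8,3)$, $(9,3)$ and $(12,1)$.

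Let $c\ge4$. Then $F$ is not secant defective, so $\eta_1\ge k+1$, and $k\le3c-3$ by Fact~\ref{fano}(iii). By the Fulton--Hansen theorem the tangent variety of $F$ has dimension $2k$. So the second fundamental form of $F$ is generically finite. Hence $q_{k-1}\ge1$ and $\Sec\LL\ne\PP^{k-1}$. In particular $\LL$ is irreducible if $k\ge2c$, since the join of two components would fill $\PP^{k-1}$. It is nondegenerate, since otherwise $p\ge2^{c-1}(k-c+2)>M_k$.

If $c\ge6$, log-concavity gives $q_{k-1-j}\ge\lceil2^{j(c-1)/(k-c)}\rceil$ for $0\le j<k-c$. For $c=6$ and $k=11,\dots,15$ this yields $p\ge95,106,115,124,134$. For $c=7$ it yields $p\ge191$, and for $c\ge8$ we use $p>2^c$. In every case $p>M_k$.

Let $c=5$. Fact~\ref{small}(ii) excludes $k=12$. For $k=10,11$, a general zero-dimensional section of $\LL$ in $\PP^5$ is cut out by at least ten independent quadrics. By Castelnuovo's lemma it has at most $12$ points. So $q_5\ge20$, and log-concavity gives $p\ge71$ and $p\geq77$ respectively. For $k=9$ and $q_8\ge2$, log-concavity gives $p\ge54$. For $k=9$ and $q_8=1$, the quadrics define a Cremona transformation of $\PP^8$. Evaluating the canonical class of the blow-up on a general line of the target gives $-9=-9q_7+4(2q_7-1)$. So $q_7=5$ and $p\ge57$. Again $p>M_k$ in every case.

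Let $c=4$. The Hodge index theorem on $\widetilde F$, applied to $T$ and $A$, gives
\begin{equation}\label{hodge}
\mu(q_{k-2}-q_{k-1})\le q_{k-1}^2 .
\end{equation}
For $k=9$ and $k=8$, Fact~\ref{small} shows that $\LL$ is $\PP^2\times\PP^2$ or its hyperplane section. So the $q_j$ are the first $k$ terms of $1,2,4,8,10,8,4,2,1$, and \eqref{hodge} gives $\deg F\le42$. Thus $\lambda\eta_2\le(k-5)(38-2k)$, which is $80$ or $66$. But \eqref{sum} gives $\lambda\eta_2=87$ or $67$.

Finally let $k=7$, so that $q_4+q_5+q_6\le17$. Log-concavity gives $q_4^3\ge64q_6$ and $q_5^3\ge8q_6^2$. Hence $q_6\le4$, $q_5>q_6$ and $q_4\ge q_6+2$. By \eqref{sum} and \eqref{lam},
\[
18\lambda+p-20+2q_4+q_5\le\lambda(p+\mu)\le3p-32 .
\]
This gives $18\lambda\le20+q_5+2q_6\le35$, so $\lambda=1$. Then $\mu\ge2q_4+q_5-2>q_6^2$, contradicting \eqref{hodge}.
\end{proof}

\subsection{Fibrations over a surface}

\begin{proposition}\label{s2}
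The case $s=2$ does not occur.
\end{proposition}

\begin{proof}
By Lemma~\ref{hor}, $\LL^h$ consists of $\sigma\le2$ points.

\emph{The case $c=0$.} By Fact~\ref{adj}(iii), $X=\PP(\E)$. Put $\fa=c_1(\E)$. Lemma~\ref{local}(i) gives $\deg X=2r+3+\binom r2-\sigma$, so $h_0=1$ by \eqref{deg}. This determines $P(t)=\chi(\O_X(t))$, and the sectional genus gives $(K_Z+\fa)\fa=(r-1)(r+2)$. Put $\rho_t=\binom{t+r-2}t$. By \eqref{Qscroll} and Riemann--Roch on $Z$,
\[
\chi(N^*(t))=(r+4)P(t-1)-2P(t)+\rho_{t-1}(\fa^2-r-4)+\rho_tc_2(Z)-\tbinom{t+r-2}{t-1}(r-1)(r+2).
\]
The two equations \eqref{chi} with $q=2$ become
\[
\tfrac{r+1}3c_2(Z)+\fa^2=r^2+5r+6-\tfrac2r,\qquad \tfrac{r+2}4c_2(Z)+\fa^2=r^2+\tfrac{19}4r+\tfrac{11}2 .
\]
So $c_2(Z)=3+12/r$ and $\fa^2=r^2+4r+1-6/r$. Hence $r=6$, $K_Z^2=7$, $\fa^2=60$ and $K_Z\fa=-20$. This violates the Hodge index theorem.

\emph{The case $c=1$.} Here $i=r-2$, $r\le7$, $p=2k-\sigma$ and $\deg X=r^2+4-\sigma$. Since $h_3\ge0$, \eqref{deg} gives $h_0\le1$. The class $H^k$ is the sum of the image of $\Omega$, the $\sigma$ lines of $\LL^h$, and a cycle on $F$. So $L\cdot\Omega=l_1-\sigma(k-3)$, and \eqref{omega} and \eqref{l1} give $h_0\ge1$. Thus $h_0=1$, $h_3=\binom k2-\sigma$ and $l_1=2k^2-k-5-3\sigma$.

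Away from finitely many points of $Z$, the variety $X$ is a divisor of class $2H-\fb$ in a projective bundle $\PP(\E)$. There $Q$ is the right side of \eqref{Qscroll} plus $\O(\fb)$. Put $\fa=c_1(\E)$. We find that $u_j$ is the coefficient of $t^j$ in
\[
\frac{2(L\fa)z^3}{(1-t)^{r+4}}-\frac{(L\fb)z^3+2(LK_Z)tz}{(1-t)^{r+3}} .
\]
The three intersection numbers are integers. They satisfy $L(2\fa-\fb)=l_1$ and, by Riemann--Roch on $Z$, $L(\fa-\fb)=2(h_3-1)$. Expanding gives
\[
\begin{array}{ll}
r=4:\ u_3\equiv0\pmod4,&\quad r=5:\ u_4\equiv36+76\sigma\pmod{96},\\
r=6:\ u_5\equiv10+239\sigma\pmod{330},&\quad r=7:\ u_5\equiv0\pmod2 .
\end{array}
\]
Each of these contradicts \eqref{values}.

\emph{The case $c=2$.} The fibre $F$ is not a cubic, and by Lemma~\ref{pos} it is not an intersection of two quadrics. If $f=3$, then $\LL$ has at most three points, and $p\ge13>M_4$. Otherwise $F$ is a section of $\GG(1,4)$ of dimension $4$, $5$ or $6$, or $\PP^2\times\PP^2$. The last factor in \eqref{yseries} is $5+5t+2t^2$ in the first three cases and $6+12t+12t^2+6t^3+3t^4$ in the fourth. This gives $y_f=-62,-254,-960,-105$, whereas $y_f>0$.

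\emph{The case $c\ge3$.} Since $L\cdot\Omega\ge0$, \eqref{omega} gives $2i\ge k$, that is, $k\ge2c$. By \eqref{lower}, $2^c(k-c+1)\le M_k+2$. So either $k\ge3c+3$, or $c=3$ and $k\in\{10,11\}$. In both cases $\LL^v\subset\PP^{f-1}$ is a complete intersection of $c$ quadrics. In the first case it is connected, and it is nondegenerate since otherwise $p\ge4B_3(k-2)-2>M_k$; so Fact~\ref{small}(i) applies. In the second case \eqref{cone} gives $p\ge8(k-2)+(k-4)(8-\deg\LL^v)-2$, which forces $\deg\LL^v=8$.

The second fundamental form of $F$ therefore has at most $c$ independent quadrics. Its third fundamental form consists of cubics singular along $\LL^v$, by the prolongation property \cite{GH}, and there are none. So the span $\langle F\rangle$ has dimension at most $f+c$. Now $X\cap T_xF$ is the cone over $\LL^v$, which lies in $F$ and has dimension $f-c$ and degree $2^c$. It follows that $\dim\langle F\rangle=f+c$, that $\deg F\ge2^c$, and that $X\cap\langle F\rangle$ has dimension $f$. Hence $F$ is a complete intersection of $c$ quadrics, contrary to Lemma~\ref{pos}.
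\end{proof}

\subsection{Conclusion of the proof}
By Lemma~\ref{list} and Propositions~\ref{s1} and~\ref{s2}, we are left with $(s,c)=(3,0)$. Here $i=r-2$ and $r\le7$. Lemma~\ref{local}(i) gives
\[
\deg X=2r+3+\tbinom r2+\tbinom r3-\sigma,
\]
where $\sigma\ge0$ is the total contribution of $\LL^h\subseteq\PP^1$. We have $\sigma=0$ if $r=4$, $\sigma\le2$ if $r=5$, and $\sigma\le7$ if $r=6$. Put $\omega=h_0-1$. Then \eqref{deg} and \eqref{l1} express $h_3$ and $l_1$ in terms of $\sigma$ and $\omega$. Moreover $e_0=\deg X$, and
\begin{equation}\label{e12}
e_1=ke_0-l_1,\qquad e_2=12(h_0+h_3)+\tfrac12(r-3)(r+2)e_0-(r+1)l_1-l_2 .
\end{equation}
The last equation is Noether's formula for a surface section of $X$. By \eqref{de}, these values determine $d_r$, $d_{r-1}$ and $d_{r-2}$.

By Fact~\ref{adj}(iii), $X=\PP(\E)$ if $r\ge5$. If $r=4$, the same holds over a general member of a high multiple of $L$, which suffices for the intersection numbers containing a factor $L$. Put $\fa=c_1(\E)=L-K_Z$, $\alpha=L\fa^2$ and $w=t(1-t)$. We have $l_2=L^2\fa$ and $l_1=\alpha/2+L\ch_2(\E)$. Riemann--Roch gives $Lc_2(Z)=12(h_3-h_0)-l_2-\alpha$. So by \eqref{push}, $u_j$ is the coefficient of $t^j$ in
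\begin{equation}\label{useries}
\frac{l_1z^4+12(h_3-h_0)zw^2-l_2zw(z^2+w)-\alpha t^3z(2-3t)}{(1-t)^{r+7}} .
\end{equation}

For $r=7$ this gives $u_5=-168l_1+2496(h_3-h_0)-286l_2-118\alpha$. This is even, contrary to \eqref{values}.

For $r=4$ we have $h_3=4-6\omega\ge0$, and $l_1=13-6\omega\le13$ by \eqref{omega}. So $\omega=0$. Then \eqref{e12} gives $l_2=d_2-14\ge5$, and $u_3=22$ gives $\alpha=50-7l_2$. As $\E$ is ample, $\alpha=l_1+Lc_2(\E)>13$. Hence $l_2=5$ and $\alpha=15$, and the Hodge index theorem gives $L^3=1$ on $Z$. Since $h^0(L)=4$, we have $(Z,L)=(\PP^3,\O(1))$ by \cite[(1.1)]{Fuj}. But then $\alpha=25$.

For $r=5,6$ we also use \eqref{push} with $\theta=1$. It shows that $e_j$ is the coefficient of $t^j$ in $R(t)/(1-t)^{r+8}$, where
\begin{multline*}
R=\tfrac16\fa^3z^6+\fa\ch_2(\E)z^5+2\ch_3(\E)z^4(1-w)-\tfrac12K_Z\fa^2z^4w\\
-K_Z\ch_2(\E)z^3w+c_2(Z)\fa z^2w^2+c_3(Z)w^3 .
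\end{multline*}
Write $R=\sum\kappa_jz^j=\sum R_jt^j$. Since $4w=1-z^2$, we have $\kappa_1=0$ and $\kappa_5-3\kappa_3=L\ch_2(\E)$. Equivalently,
\begin{gather}
16R_1+16R_2+12R_3+8R_4+5R_5+3R_6=0,\label{R1}\\
\alpha=2l_1+9R_1+9R_2+6R_3+3R_4+R_5 .\label{R2}
\end{gather}
The coefficients $R_0,\dots,R_r$ are determined by $e_0,\dots,e_r$.

Let $r=5$. Equate \eqref{useries} with the two values in \eqref{values}, and use \eqref{R2}. Eliminating $\alpha$ gives
\begin{align*}
69l_2-26d_2&=1019-271\sigma-2334\omega,\\
111l_2-34d_2&=1801-425\sigma-4266\omega .
\end{align*}
So $15d_2=310+21\sigma-980\omega$. Thus $d_2<24$ if $\omega\ge0$, and $d_2\ge86$ if $\omega<0$. Both contradict \eqref{values}.

Let $r=6$. The same equations, together with \eqref{R1}, give
\begin{align*}
1349l_2+97d_3-239d_2&=82405-4840\sigma-82368\omega,\\
1330l_2-365d_3+60d_2&=60720-7306\sigma-49660\omega,\\
3233l_2-1159d_3+285d_2&=135081-19304\sigma-92144\omega .
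\end{align*}
So $48045\,d_2=559520+67263\sigma-13571740\omega$. Thus $d_2<22$ if $\omega\ge0$, and $d_2>290$ if $\omega<0$. Both contradict \eqref{values}. This proves Theorem~\ref{main}. \qed

\section{Proof of Theorem \ref{higher}}\label{high}
Let $a\ge3$. By Fact~\ref{graph}, $2r-n=(a-2)m+m'-3$. Since $m\ge2$ and $r\ge4$, this is at least two unless $(n,a,b)$ is $(7,3,3)$ or $(9,3,7)$.

In the case $(9,3,7)$ we have $r=5$. By the Barth--Larsen theorem \cite[3.2]{La}, $X$ is simply connected and $H^2(X,\mathbb Z)/\mathbb ZH$ is torsion free. So Proposition~\ref{scalar} shows that the Picard number is at least two. This is case (B).

In the case $(7,3,3)$, Staglian\`o \cite[Theorem~0.6]{St} proved that $X$ is a fourfold of degree $12$, fibred over $\PP^1$ in sextic del Pezzo threefolds $F$. The self-intersection formula $c_3(N)=12H^3$ gives $c_3(N)\cdot F=72$. On the other hand $c(N|_F)=(1+H)^8/c(T_F)$, with $c_1(T_F)=2H$ and $c_2(T_F)H=12$. This gives $c_3(N)\cdot F=96-c_3(T_F)$. Since $c_3(T_F)$ is $6$ or $8$, this case does not occur.

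In all other cases $\operatorname{Pic}X=\mathbb ZH$ by Barth--Larsen. By Proposition~\ref{scalar}, $X$ has codimension three, $K_X=0$, $n=2a$, $b=2a-1$ and $a\ge4$. By Kodaira vanishing, Barth's theorem and Serre duality, $H^j(\O_X(t))=0$ for $0<j<r$ and all $t$. We show that $H^1(\I_X(t))=0$ for all $t$ as well. This is known for $t\ge a-1$.

Otherwise take $t$ maximal with $H^1(\I_X(t))\neq0$, and a section $g$ of $\O_X(t)$ that is not a polynomial. There are forms $f_j$ with $f_j=x_jg$ on $X$. The skew matrix $x\wedge f=(x_jf_l-x_lf_j)$ is non-zero and vanishes on $X$. By \eqref{chi} we have $t=a-2$, and $x\wedge f=\Lambda(\varphi(x))$ for a skew matrix $\Lambda$ of linear forms. So $\Lambda$ parametrizes a linear space in $\GG(1,n)$ whose lines cover $\PP^n$. These lines must pass through a fixed point $o$. Hence $x\wedge f=u\cdot(x\wedge o)$, where $u$ is a form of degree $a-1$ vanishing on $X$. This contradicts \eqref{chi}.

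Thus $X$ is arithmetically Gorenstein of codimension three, with trivial canonical bundle. By \cite{BE} its ideal is generated by the submaximal Pfaffians of a skew matrix, and a generator of degree $e$ corresponds to a syzygy of degree $2a+1-e$. Generators have degree at least $a$, and syzygies have degree at least $a+1$. So all generators have degree $a$, and the matrix is linear of size $2a+1$. The locus where it has corank at least five has codimension at most ten, and $X$ is not a local complete intersection there. Hence $2a<10$. This is case (A). \qed

\section{Examples}\label{ex}
All the entries I--XVI of Table~\ref{tab} occur. For I--XII we refer to \cite{St} and the references there.

\subsection{The Severi varieties}
The secant variety of a Severi variety is a cubic hypersurface. The partial derivatives of its equation give an involution whose base scheme is the Severi variety \cite{ESB}. This accounts for XIII, XV and XVI.

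\subsection{A Pfaffian fivefold in $\PP^8$}
We recall the Pfaffian construction of \cite[4.2]{ESB}. Let $\Lambda(x)$ be a general $9\times9$ skew matrix of linear forms on $\PP^8$. Its $8\times8$ Pfaffians define a smooth fivefold $X$ of degree $30$, and the map $\varphi(x)=\ker\Lambda(x)$. For fixed $y$, the equations $\Lambda(x)y=0$ are linear in $x$, and at most eight of them are independent. So they have a solution. The solutions $(x,y)$ with $x\in X$ form a set of dimension seven. Hence $\varphi$ is dominant with linear general fibre, and so it is birational. This is XIV.

\end{document}
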